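\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\title{Continuity of Lyapunov Exponents without Fiber Bunching:\\ from Smooth Cocycles of Arbitrary Rank to Expanding Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider smooth invertible linear cocycles of arbitrary rank over expanding maps of closed manifolds. We prove that all Lyapunov exponents of a H\"older equilibrium state depend continuously on the map, the cocycle and the potential. Neither fiber bunching, nor irreducibility, nor simplicity of the spectrum is assumed. As an application, in every dimension, each Lyapunov exponent of the absolutely continuous invariant measure of a $C^\infty$ expanding map is a continuous function of the map.

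The obstacle is the \emph{reducible limit}, in which an invariant subbundle of slow vectors appears and can trap the solutions of nearby systems for arbitrarily long times. Using time dependent Lyapunov functionals and a second moment estimate, we bound the mean trapping time of solutions that start outside this subbundle, uniformly in the limit.
\end{abstract}

\tableofcontents

\section{Introduction}

Lyapunov exponents are the growth rates of a linear evolution whose coefficients are driven by a dynamical system. They involve a limit of infinite time, so it is not clear that a small error in the coefficients leads to a small error in the exponents. In general it does not. Discontinuity is common for continuous cocycles over invertible maps \cite{Bochi}, and over irrational rotations it occurs even in the $C^\infty$ topology \cite{WY}. See \cite{Viana} for an account of the subject.

For independent products of matrices the situation is well understood. Furstenberg and Kifer \cite{FK} proved continuity under an irreducibility condition. This condition was removed by Bocker and Viana \cite{BV} in dimension two, and by Avila, Eskin and Viana \cite{AEV} in every dimension. A pointwise H\"older estimate for simple exponents was recently obtained in \cite{Bar}.

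Less is known when the matrices are functions on a chaotic system. In rank two, continuity holds for Markov products \cite{MV} and for H\"older cocycles that are \emph{fiber bunched}, i.e.\ whose deviation from conformality is dominated by the hyperbolicity of the base \cite{BBB}. See also \cite{FM}, and \cite{VY} for an expanding base. There are H\"older cocycles that are not fiber bunched and at which continuity fails \cite{BV,But}. In higher rank, the results known to us need further structure, such as a dominated splitting, or fiber bunching together with pinching and twisting \cite{DKP}. Another line of work relates the exponents of derivative cocycles to the convergence of entropy \cite{BCS,BLT}. The actual role of fiber bunching is singled out as a major open question in \cite[\S1]{AEV}.

Here we answer this question for smooth cocycles over expanding maps: \emph{the whole spectrum is continuous, in every rank and with no bunching condition} (Theorem \ref{th:main}). The base map and the equilibrium state may vary as well. At each given system, closeness in some finite $C^r$ norm is enough. Invertible hyperbolic base maps are not covered.

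Part of our argument resembles the Lyapunov functional method of Arnold, Jin and W\"ohrer \cite{AJW}, which builds on \cite{Mon}. They treat ODEs whose eigenvector structure changes in a limit. They measure solutions in time dependent semi-norms whose kernels move with the flow, estimate these by induction along a Jordan chain, and obtain constants that are uniform in the limit. We face the analogous degeneration of the Oseledets spaces. Our semi-norms are the distances to planes transported by the cocycle, and our induction runs along the dimension of these planes.

The slow subbundle, called the \emph{equator}, comes from \cite{FK,AEV}. Logarithms of angles as drift functions and an induction over Grassmannians also appear in \cite{AEV}. In \S\ref{sec:cocycles} we replace fiber bunching by a regularity estimate in the spirit of \cite{LY,Yom}. In \S\ref{sec:lyap} the functional shows that two suitable solutions cannot be trapped together for long. We then start a copy of one solution at every possible time and count the trapped copies. Their mean number is the mean trapping time, as in Little's formula \cite{Lit}, and the estimate for pairs controls their second moment. This step takes the place of the coupling constructions in \cite{AEV,BBB}. Applications are given in \S\ref{sec:appl}.

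\section{Smooth cocycles over expanding maps}\label{sec:cocycles}

In this section we state the main result and prepare two tools: a regularity estimate for transported sections, and a description of the limit cocycle.

\subsection{Setting and main result}

Let $M$ be a closed connected manifold and $V$ a smooth real vector bundle of rank $d$, realized as a subbundle of some $M\times\R^{d'}$. Fix $\alpha\in(0,1]$. A \emph{system} $(g,B,\psi)$ consists of an expanding map $g$ of $M$, linear isomorphisms $B(x):V_x\to V_{g(x)}$, and a potential $\psi\in C^\alpha(M)$. We regard $B$ as a matrix function that vanishes on $V_x^\perp$, and write $B^t(x):=B(g^{t-1}x)\cdots B(x)$. Let
\[
\lambda_1(g,B,\psi)\ge\dots\ge\lambda_d(g,B,\psi)
\]
be the Lyapunov exponents with respect to the equilibrium state $\mu_{g,\psi}$.

\begin{theorem}\label{th:main}
Let $(f,A,\varphi)$ be a system with $f$ and $A$ of class $C^\infty$. Then there exists $r\in\mathbb N$ such that $\lambda_1,\dots,\lambda_d$ are continuous at $(f,A,\varphi)$ in the $C^r\times C^r\times C^\alpha$ topology.
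\end{theorem}

We fix the \emph{limit system} $(f,A,\varphi)$, a Riemannian metric, and $\theta<1$ with $\|Df^{-1}\|<\theta$. The following facts are classical \cite{Bow,PU,Shub}.

\begin{enumerate}
\item The map $f$ has Markov partitions $\{R_a\}$ of arbitrarily small diameter, in which each $R_a$ is the closure of its interior. Let $(\Sigma,S)$ be the corresponding one-sided mixing subshift and $\pi_f:\Sigma\to M$ the coding. Every nonempty open set is mapped onto $M$ by some iterate of $f$.
\item Each $g$ that is $C^1$ close to $f$ is conjugate to $f$ by a homeomorphism close to the identity. This gives codings $\pi_g:\Sigma\to M$ that converge uniformly to $\pi_f$.
\item The measure $\mu_{g,\psi}$ is the image under $\pi_g$ of the Gibbs measure $\nu$ of $\psi\circ\pi_g$. It is ergodic, and $g$ maps null sets to null sets. The potentials $\psi\circ\pi_g$ have bounded H\"older norms and converge uniformly. Hence the Gibbs constants are uniform, and $\nu$ converges weakly to the measure $\nu_*$ of the limit system.
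\end{enumerate}

The sum $\lambda_1+\dots+\lambda_i$ is the top exponent of the exterior power $\Lambda^iB$. So it suffices to treat $\lambda_1$ in arbitrary rank. It is upper semicontinuous, being the infimum of the continuous functions $\frac1n\int\log\|B^n\|\,d\mu_{g,\psi}$, and it is continuous if $d=1$. \emph{It remains to prove lower semicontinuity of $\lambda_1$ for $d\ge2$.}

Take closed geodesic balls $U_a$ of a common small radius, centered in $R_a$, with the partition much finer than this radius. Then $U_a$ contains $R_a$ and $\pi_g[a]$, and each allowed transition $a\to b$ determines an inverse branch $U_b\to U_a$ of $g$. For $\omega\in\Sigma$ let $h_t:U_{\omega_t}\to U_{\omega_0}$ be the composition of these branches, and put
\[
x_t:=\pi_g(S^t\omega),\qquad I_t:=h_t(U_{\omega_t}).
\]
The sets $I_t$ decrease, contain $x_0$, and have diameter at most $\theta^t$. Let $\F_t$ be the $\sigma$-algebra generated by $\omega_0,\dots,\omega_t$.

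A \emph{law} on the cylinder $[a]$ is the conditional distribution of $S^t\omega$ under $\nu$, given a word $\omega_0\dots\omega_t$ that ends in $a$. By the Gibbs property there is $D\ge1$, uniform for nearby systems, such that every law satisfies
\begin{equation}\label{eq:gibbs}
D^{-1}\nu\le\P\le D\nu\qquad\text{on }[a].
\end{equation}
Whenever an object is given on $U_a$, the symbols $\P$ and $\E$ refer to an arbitrary law on $[a]$. Conditionally on $\F_t$, the sequence $S^t\omega$ is again distributed by a law. Thus all our estimates can be restarted at stopping times.

Write $\lambda:=\lambda_1(f,A,\varphi)$. Let $\gamma>0$ be the gap between $\lambda$ and the next smaller exponent, with $\gamma:=1$ if there is none. Choose $\rho>1$ with $\|\Lambda^jA(x)^{\pm1}\|<\rho$ for all $j$ and $x$. We now fix $\eps_0$ and an integer $r\ge2$ by
\begin{equation}\label{eq:r}
\eps_0:=\min\Big\{\frac1{32},\ \frac1{12D},\ \frac{\gamma}{10\gamma+40\log\rho}\Big\},\qquad
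r\ge\frac{48\log\rho}{\eps_0\log(1/\theta)}.
\end{equation}
In particular $\theta^{r/8}\le\rho^{-6}$.

A statement holds \emph{near the limit} if it holds for all systems in some $C^r\times C^r\times C^\alpha$ neighborhood of $(f,A,\varphi)$. The neighborhood may depend on the numbers fixed earlier in the statement, but not on sections, laws or stopping times. Constants $C$ may change from line to line. They never depend on the nearby system, on sections, laws or stopping times, or on the parameter $H$ used below.

\subsection{Regularity of transported sections}

Let $\|u\|_r$ be the norm of $W^{r,\infty}=C^{r-1,1}$ in normal coordinates on $U_a$, and $\|u\|_0\le\|u\|_r$ the supremum norm. Closed balls of $W^{r,\infty}$ are compact in $C^{r-1}$. All sections below are of this class.

Consider a family of cocycles $L$ over nearby maps $g$, bounded in $W^{r,\infty}$ and with $\sup\|L^{\pm1}\|<\rho$. We shall use the cocycles $\Lambda^jB$, the identity cocycle, and one quotient of $A$. A section $u$ on $U_{\omega_0}$ is transported to the $\F_t$-measurable section
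\[
u_t:=(L^tu)\circ h_t\qquad\text{on }U_{\omega_t}.
\]
It satisfies the Lasota--Yorke type inequality
\begin{equation}\label{eq:LY}
\|u_n\|_r\le C\rho^n\big(\theta^{rn}\|u\|_r+\|u\|_0\big),\qquad n\ge0.
\end{equation}
Indeed, the chain rule gives $\|u_k\|_r\le C(\theta^r\sup\|L\|)^k\|u\|_r+C_k\|u\|_{r-1}$. For a fixed large $k$, interpolation turns this into $\|u_k\|_r\le(\rho\theta^r)^k\|u\|_r+C\|u\|_0$. Iterating, with $\|u_t\|_0\le\rho^t\|u\|_0$, we obtain \eqref{eq:LY}. Two applications of \eqref{eq:LY} show that, for $\eta\ge\theta^{rn}$,
\begin{equation}\label{eq:flat}
\sup_{I_n}|u|\le\eta\|u\|_r\quad\Longrightarrow\quad\|u_{2n}\|_r\le C\rho^{2n}\eta\,\|u\|_r.
\end{equation}

On most of the sets $I_n$, a smooth function is either very small or of almost constant size:

\begin{lemma}\label{lem:dich}
Near the limit, every function $u$ on $U_a$ with values in a fixed finite dimensional normed space and with $\|u\|_r\le1$ satisfies, for all $n\ge1$,
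\[
\P\Big(\sup_{I_n}|u|\ge\theta^{rn/4}\ \text{ and }\ \sup_{I_n}|u|>2\inf_{I_n}|u|\Big)\le\frac Cn .
\]
\end{lemma}

A nowhere vanishing section cannot decay faster than $\rho^{-t}$, so it cannot be very small too often. For such a section define $\cN(u):=\|u\|_r/\inf|u|$.

\begin{lemma}\label{lem:reg}
There exist $K_0$ and $C$ such that, near the limit, every nowhere vanishing section $u$ and every bounded stopping time $\tau$ satisfy
\begin{equation}\label{eq:reg}
\E\,\#\{t<\tau:\cN(u_t)>K_0\}\le\eps_0\,\E\tau+C\big(1+\log\cN(u)\big).
\end{equation}
Moreover, for every $T\ge1$, with probability at least $1-C/T$,
\begin{equation}\label{eq:reg2}
\#\{t<T:\cN(u_t)>K_0\}\le2\eps_0T+C\big(1+\log\cN(u)\big).
\end{equation}
\end{lemma}

Both lemmas are proved in Appendices \ref{pr:dich} and \ref{pr:reg}. Applying \eqref{eq:reg} to truncations of the first time with $\cN(u_t)\le K_0$, we see that this time has mean at most $C(1+\log\cN(u))$.

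\subsection{The equator and the reducible limit}

Let $\mu:=\mu_{f,\varphi}$. For $\mu$-almost every $x$, the vectors of $V_x$ whose exponent under $A$ is smaller than $\lambda$ form a proper subspace $F_x$. Call a local $W^{r,\infty}$ section \emph{slow} if it lies in $F$ almost everywhere. Define the \emph{equator}
\[
W_x:=\{y(x): y\text{ is a slow section defined near }x\}.
\]
This is a subspace, and $A(x)W_x\subset W_{f(x)}$. Its dimension is maximal on a nonempty open set, and hence everywhere, since an iterate of that set covers $M$. So $W$ is an invariant subbundle of class $W^{r,\infty}$. It is contained in $F$ almost everywhere, and its rank is smaller than $d$.

For nearby systems $W$ is almost invariant. For fixed $t$, uniformly in $v\in V$,
\begin{equation}\label{eq:almost}
\rho^{-t}\dist(v,W)-o(1)|v|\le\dist(B^tv,W)\le\rho^t\dist(v,W)+o(1)|v|
\end{equation}
as the system tends to the limit. Over bounded times, smooth sections outside $W$ grow at the top rate:

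\begin{lemma}\label{lem:growth}
For every $\eps>0$ there is $\beta>0$ with the following property. For every $p>0$ there is $C$ such that, for $H\ge1$ and $n\ge CH$, near the limit, the following holds. If $y$ is a section on $U_a$ with $\|y\|_r\le1$, and $v:=y(x_0)$, then outside an event of probability at most $p$ the inequality $\dist(v,W)\ge e^{-H}$ implies
\begin{enumerate}
\item[\rm(a)] $\dist(B^tv,W)\ge e^{\lambda t-\eps n}$ for all $t\le n$;
\item[\rm(b)] $\dist(B^tv,W)\ge\beta|B^tv|$ for all but at most $\eps n$ of the times $t<n$;
\item[\rm(c)] $\|B^n|_{W_{x_0}}\|\le e^{(\lambda-\gamma+\eps)n}$.
\end{enumerate}
\end{lemma}

The proof is given in Appendix \ref{pr:growth}. The next example shows why an estimate over bounded times is not enough.

\begin{example}
Let $\int\log|a_1|\,d\mu>\int\log|a_2|\,d\mu$, and consider
\[
A=\begin{pmatrix}a_1&0\\0&a_2\end{pmatrix},\qquad
B=\begin{pmatrix}a_1&b\\c&a_2\end{pmatrix}
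\]
over $f$, with small smooth functions $b$ and $c$. Here $W$ is the second axis. If $|a_1|<|a_2|$ at a fixed point of $f$, a long visit to that point drives solutions towards $W$. If the support of $b$ has measure $p$, a solution in $W$ stays there for a mean time at least of order $1/p$. Hence no bound on the exit time is uniform in both $B$ and the initial direction.\hfill$\Diamond$
\end{example}

\section{Lyapunov functionals for plane fields}\label{sec:lyap}

We now bound the mean exit time for data that start \emph{outside} the equator. The main theorem needs this for lines only, but the proof passes through planes of all dimensions.

\subsection{Free plane fields}

A \emph{$j$-plane field} $Y$ on $U_a$ is given by a nowhere vanishing decomposable section $u$ of $\Lambda^jV$. The transported field $Y_t$ is given by $u_t$. With $\Pi$ denoting orthogonal projections, put
\[
\|Y\|_r:=\big\|u/|u|\big\|_r,\qquad \delta(Y):=\|\Pi_{W^\perp}\Pi_Y\|,\qquad \delta_t(Y):=\delta(Y_t)(x_t).
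\]
Thus $\delta(Y)$ is a function on $U_a$: the largest distance from a unit vector of $Y$ to $W$. We have $\|Y\|_r\le C\cN(u)^r$. Since $\Pi_Y$ is quadratic in $u/|u|$, also $\|\Pi_Y\|_r\le C\|Y\|_r^2$.

We call $Y$ \emph{regular} if $\|Y\|_r\le K$, where $K$ is so large that $\cN(u)\le K_0$ implies regularity. Then Lemma \ref{lem:reg} bounds the number of irregular times, with $\|Y\|_r$ in place of $\cN(u)$.

We call $Y$ \emph{$H$-free} if $\|Y\|_r\le e^H$ and $Y$ has a section $y$ with
\begin{equation}\label{eq:free}
\|y\|_r\le1,\qquad\dist(y,W)\ge e^{-H}\quad\text{on all of }U_a.
\end{equation}
In this case $\delta(Y)\ge e^{-H}$ everywhere. Conversely, a bound at one point gives freeness a little later:

\begin{lemma}\label{lem:loc}
There is $C_1$ such that, for $H\ge1$ and $t\ge C_1H$, near the limit, the following holds. If $\|Y\|_r\le e^H$ and $\delta_0(Y)\ge e^{-H}$, then $Y_t$ is $C_1t$-free.
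\end{lemma}

\begin{proof}
Pick a unit vector $v\in Y(x_0)\subset\R^{d'}$ with $\dist(v,W)\ge e^{-H}$, and put $y:=\Pi_Yv$. Then $\|y\|_r\le Ce^{2H}$. If $C_1$ is large, this gives $\dist(y,W)\ge e^{-H}/2$ on $I_t$. By \eqref{eq:LY} and \eqref{eq:almost},
\[
\|y_t\|_r\le C\rho^te^{2H},\qquad\dist(y_t,W)\ge\tfrac14\rho^{-t}e^{-H},\qquad\|Y_t\|_r\le C(\rho^{2t}e^H)^r .
\]
As $H\le t$, the section $y_t/\|y_t\|_r$ proves the claim.
\end{proof}

\begin{lemma}\label{lem:return}
There is $H_0\ge1$ with the following property. For every $p>0$ there is $C$ such that, for $H\ge1$ and $n\ge CH$, near the limit, every $H$-free field $Y$ satisfies
\[
\P\big(Y_t\text{ is $H_0$-free for some }t\in[n,2n]\big)\ge1-p .
\]
\end{lemma}

\begin{proof}
Use Lemma \ref{lem:growth}(b) with $\eps=\frac18$, and \eqref{eq:reg2}, both over $2n$ steps. With probability at least $1-p$, at most $n/4$ times $t<2n$ have $\delta_t(Y)<\beta$, and at most $n/4$ are irregular. So some $t\in[n,3n/2]$ is regular with $\delta_t(Y)\ge\beta$. By Lemma \ref{lem:loc}, $Y_{t+m}$ is $H_0$-free, where $m$ and $H_0$ depend only on $K$, $\beta$ and $C_1$. Finally take $C\ge2m$.
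\end{proof}

We shall prove the following two statements by downward induction on $j$.

\begin{enumerate}
\item[$(R_j)$] There are $H_j\ge H_0$ and $C$ such that, for each $H\ge1$, near the limit, every $H$-free $j$-plane field $X$ satisfies
\[
\E\tau_X\le CH,\qquad\text{where }\tau_X:=\min\{t\ge0:X_t\text{ is $H_j$-free}\}.
\]
\item[$(O_j)$] There are $\beta>0$ and $C$ such that, for each $H\ge1$, near the limit, every $H$-free $j$-plane field $X$ and every bounded stopping time $\tau$ satisfy
\[
\E\,\#\{t<\tau:\delta_t(X)<\beta\}\le\eps_0\,\E\tau+CH .
\]
\end{enumerate}
Statement $(O_d)$ is trivial, because $\delta(V)\equiv1$. We show $(O_{j+1})\Rightarrow(R_j)\Rightarrow(O_j)$ for $1\le j<d$.

\subsection{Construction of Lyapunov functionals}

Given a plane field $Y$, define the time dependent semi-norm
\[
|v|_t:=\dist\big(v,Y_t(x_t)\big),\qquad v\in V_{x_t}.
\]
Its kernel moves with the evolution. For a solution $v_t=B^tv_0$ with $v_0\notin Y(x_0)$, we compare it with the Euclidean norm:
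\begin{equation}\label{eq:Psi}
\Psi_t:=\log\frac{|v_t|}{|v_t|_t}\ge0,\qquad|\Psi_{t+1}-\Psi_t|\le2\log\rho .
\end{equation}
Suppose that $v_t$ and $Y_t$ are close to the equator, while their span is not. Then the norm grows slowly and the semi-norm grows at the top rate, so that $\Psi_t$ decreases. Statement $(O_{j+1})$ controls the span, and this leads to:

\begin{lemma}\label{lem:pair}
Assume $(O_{j+1})$. There are $H_j\ge H_0$ and $C$ such that, for each $H\ge1$, near the limit, the following holds. Let $X,Y$ be $j$-plane fields on the same ball, where $X$ is $H$-free, $Y$ is regular, and $\delta(Y)\le e^{-H}/2$ everywhere. Then
\[
\E\min\{\tau_X,\tau_Y\}\le CH .
\]
\end{lemma}

\begin{proof}
Let $y$ be the section of $X$ from \eqref{eq:free}. Then
\[
\dist(y,Y)\ge\dist(y,W)-\delta(Y)|y|\ge e^{-H}/2 .
\]
If $u$ is the unit section representing $Y$, it follows that $\cN(y\wedge u)\le Ce^H$. Hence $Z:=Y\oplus\R y$ is a $CH$-free $(j+1)$-plane field. Define $\Psi_t$ by \eqref{eq:Psi} with $v_0:=y(x_0)$, so that $\Psi_0\le H+1$. Let $\beta$ be given by $(O_{j+1})$.

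Consider a time $t$ at which $Y_t$ and $Z_t$ are regular. Let $z$ be the unit section of $Z_t\cap Y_t^\perp$ obtained by contracting the unit sections that represent these two fields. Then $\|z\|_r\le CK^2$. Apply Lemma \ref{lem:growth} at time $t$ to $z/(CK^2)$, with $\eps=\gamma/8$ and $p=\eps_0$. We obtain an integer $n\ge4\log4/\gamma$, independent of $H$, such that $\dist(z(x_t),W)\ge\beta/2$ implies
\[
\dist(B^nz(x_t),W)\ge e^{(\lambda-\gamma/8)n},\qquad\|B^n|_{W_{x_t}}\|\le e^{(\lambda-7\gamma/8)n},
\]
outside an event of conditional probability at most $\eps_0$. If this event occurs, we call $t$ \emph{exceptional}.

Suppose in addition that $t$ is not exceptional, that $\delta_t(Z)\ge\beta$, and that $\delta_t(X),\delta_t(Y)\le\beta'$. Here $\beta'\le\beta/2$ is a small constant depending on $n$. Then $\dist(z(x_t),W)\ge\beta-\beta'\ge\beta/2$. Moreover, \eqref{eq:almost} gives $\delta_{t+n}(Y)\le\rho^{2n}\beta'+o(1)$. Since $v_t=\pm|v_t|_t\,z(x_t)$ modulo $Y_t(x_t)$, and $v_t\in X_t(x_t)$, we get
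\begin{align*}
\frac{|v_{t+n}|_{t+n}}{|v_t|_t}&\ge e^{(\lambda-\gamma/8)n}-\rho^n\delta_{t+n}(Y)\ge\tfrac12e^{(\lambda-\gamma/8)n},\\
\frac{|v_{t+n}|}{|v_t|}&\le e^{(\lambda-7\gamma/8)n}+\rho^n\beta'\le2e^{(\lambda-7\gamma/8)n}.
\end{align*}
Therefore
\begin{equation}\label{eq:drift}
\Psi_{t+n}-\Psi_t\le-\gamma n/2 .
\end{equation}

By Lemma \ref{lem:loc} there are constants $m$ and $H_j\ge H_0$ such that a field which is regular at time $t$, with $\delta_t>\beta'$, is $H_j$-free at time $t+m$. This fixes $H_j$. Put $\tau:=\min\{\tau_X,\tau_Y,T\}$ for an integer $T$, and let $b$ be the number of times $t<\tau$ at which \eqref{eq:drift} fails. At each such time $t<\tau-m$, one of five things happens: $X_t$, $Y_t$ or $Z_t$ is irregular, $\delta_t(Z)<\beta$, or $t$ is exceptional. Using \eqref{eq:reg}, $(O_{j+1})$ and $\{t<\tau\}\in\F_t$, we find
\[
\E b\le5\eps_0\,\E\tau+CH .
\]
On the other hand, \eqref{eq:Psi} and \eqref{eq:drift} give
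\[
-\sum_{t<n}\Psi_t\le\sum_{t<\tau}(\Psi_{t+n}-\Psi_t)\le-\frac{\gamma n}2(\tau-b)+2nb\log\rho .
\]
Hence, by \eqref{eq:r},
\[
\frac\gamma2\,\E\tau\le\Big(\frac\gamma2+2\log\rho\Big)\E b+CH\le\frac\gamma4\,\E\tau+CH .
\]
It remains to let $T\to\infty$.
\end{proof}

\subsection{Uniform return estimates in the reducible limit}

Next we pass from pairs of fields to a single field.

\begin{lemma}\label{lem:count}
Statement $(O_{j+1})$ implies $(R_j)$, with $H_j$ from Lemma \ref{lem:pair}.
\end{lemma}

\begin{proof}
Let $X$ be $H$-free on $U_a$, and put $\tau:=\min\{\tau_X,T\}$. Call a time $t$ \emph{hidden} if $X_t$ is regular and $\delta(X_t)\le e^{-H}/2$ on its whole ball. This event belongs to $\F_t$. We first show that
\begin{equation}\label{eq:hidden}
\E\,\#\{t<\tau:t\text{ is not hidden}\}\le3\eps_0\,\E\tau+CH .
\end{equation}
Let $m:=\lceil C_2H\rceil$ with a large constant $C_2$. At a regular time $t$, the function $q:=\Pi_{W^\perp}\Pi_{X_t}$ satisfies $\|q\|_r\le K'$ for a constant $K'\ge1$, and $|q|=\delta(X_t)$. We distinguish three cases, where $I_m$ refers to the sequence $S^t\omega$.

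\paragraph{Case 1; $\sup_{I_m}|q|<K'\theta^{rm/4}$:}
By \eqref{eq:almost} and \eqref{eq:r}, on the whole ball,
\[
\delta(X_{t+m})\le K'(\rho^2\theta^{r/4})^m+o(1)\le e^{-H}/2 .
\]
So $t+m$ is hidden unless it is irregular.

\paragraph{Case 2; $\inf_{I_m}|q|\ge\frac12\theta^{rm/4}$:}
By Lemma \ref{lem:loc}, $X_{t+m'}$ is $H'$-free, for deterministic numbers $m',H'\le CH$. Lemma \ref{lem:return} provides $n\le CH$ such that, whenever $X_s$ is $H'$-free, $\tau_X\le s+2n$ with conditional probability at least $\frac12$. At most $2n$ times $s$ satisfy $s<\tau_X\le s+2n$. So the expected number of $H'$-free times $s<\tau_X$ is at most $4n$. The expected number of times $t<\tau$ in Case 2 is therefore at most $4n+m'\le CH$.

\paragraph{Case 3; neither of the above:}
By Lemma \ref{lem:dich}, this has conditional probability at most $C/m\le\eps_0$.

\paragraph{Combining the three cases:}
If $t+m$ is not hidden, then $t$ or $t+m$ is irregular, or $t$ is in Case 2 or 3. Together with \eqref{eq:reg}, this proves \eqref{eq:hidden}.

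Now extend $\tau$ by zero outside $[a]$, and put $G:=\int\tau\,d\nu\le T$. We start a copy of $X$ at every visit to $[a]$, and count the copies that have not stopped by time $T$:
\[
N:=\#\{0\le s\le T:\tau\circ S^s>T-s\}.
\]
Since $\nu$ is invariant, $\int N\,d\nu=\sum_{k=0}^T\nu(\tau>k)=G$. In the same way,
\begin{align*}
\int\binom N2d\nu&\le\sum_{t\ge1}\sum_{k\ge0}\nu\big(\tau>t+k,\ \tau\circ S^t>k\big)\\
&=\sum_{t\ge1}\int_{\{\tau>t\}}\min\{\tau-t,\ \tau\circ S^t\}\,d\nu .
\end{align*}
We condition the last integrand on $\F_t$. It vanishes unless $\omega_t=a$. If $t$ is hidden, Lemma \ref{lem:pair} with $Y=X_t$ bounds its conditional mean by $CH$. Otherwise we bound it by $\tau\circ S^t$, whose conditional mean is at most $DG$ by \eqref{eq:gibbs}. With \eqref{eq:hidden} and \eqref{eq:r} we arrive at
\[
G^2\le\int N^2d\nu\le G+CHG+2DG(3\eps_0G+CH)\le CHG+\tfrac12G^2 .
\]
Hence $G\le CH$, and $\E\tau\le DG\le CH$ for every law. Neither the constant nor the neighborhood depends on $T$, so we may let $T\to\infty$.
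\end{proof}

The linear dependence on $H$ in $(R_j)$ now shows that long excursions take up a negligible fraction of time.

\begin{lemma}\label{lem:cycle}
Assume $(R_j)$. For every $\eps>0$ and every sufficiently large $n$, near the limit, each $H_j$-free $j$-plane field $X$ satisfies
\begin{equation}\label{eq:cycle}
\E(\sigma-2n)_+\le\eps n,\qquad\text{where }\sigma:=\min\{t\ge n:X_t\text{ is $H_j$-free}\}.
\end{equation}
Moreover, $(O_j)$ holds.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:loc}, $X_{2n}$ is $2C_1n$-free. Restarting $(R_j)$ at time $2n$ gives $\E(\sigma-2n)_+\le Cn\,\P(\sigma>2n)$, with $C$ independent of $n$. Lemma \ref{lem:return} makes this probability as small as we wish, which proves \eqref{eq:cycle}.

For an $H$-free field $X$ define the stopping times
\begin{equation}\label{eq:sigma}
\sigma_0:=\tau_X,\qquad\sigma_{i+1}:=\min\{t\ge\sigma_i+n:X_t\text{ is $H_j$-free}\}.
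\end{equation}
Use \eqref{eq:cycle}, and Lemma \ref{lem:growth}(b) over $2n$ steps, with $\eps=p=\eps_0/5$ and a fixed large $n$. Given $\F_{\sigma_i}$, the expected number of $t\in[\sigma_i,\sigma_{i+1})$ with $\delta_t(X)<\beta$ is then at most $2\eps n+2pn+\eps n=\eps_0n$. The event $\{\sigma_i<\tau\}$ belongs to $\F_{\sigma_i}$, and it occurs for at most $\tau/n+1$ indices $i$. Therefore
\[
\E\,\#\{t<\tau:\delta_t(X)<\beta\}\le\E\sigma_0+\eps_0(\E\tau+n)\le\eps_0\,\E\tau+CH .\qedhere
\]
\end{proof}

This closes the induction. In particular, $(R_1)$ holds.

\begin{proof}[Proof of Theorem \ref{th:main}]
Fix $\eps>0$. Choose a line field $X\subset V\cap W^\perp$ on some ball $U_a$. It is $H$-free for some $H$. Take $n$ so large that \eqref{eq:cycle} holds for $j=1$, and that Lemma \ref{lem:growth} applies over $2n$ steps with $H_1$ and $p=\eps$. Consider a system near the limit, and the times \eqref{eq:sigma}, which are almost surely finite.

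Let $v$ be a unit vector in $X(x_0)$, and define the loss in the $i$th cycle by
\[
\Delta_i:=\Big(\lambda(\sigma_{i+1}-\sigma_i)-\log\frac{|B^{\sigma_{i+1}}v|}{|B^{\sigma_i}v|}\Big)_+ .
\]
Each step contributes at most $2\log\rho$. By Lemma \ref{lem:growth}(a), with conditional probability at least $1-\eps$, every initial segment of at most $2n$ steps contributes at most $2\eps n$. With \eqref{eq:cycle} we get
\[
\E\Delta_i\le2\eps n+2\log\rho\,(2\eps n+\eps n)=(2+6\log\rho)\,\eps n .
\]
We have $\sigma_k\ge kn$, and $\limsup_t\frac1t\log|B^tv|\le\lambda_1(g,B,\psi)$ almost surely. So Fatou's lemma yields
\[
\lambda-\lambda_1(g,B,\psi)\le\E\liminf_{k\to\infty}\frac1{kn}\sum_{i<k}\Delta_i\le(2+6\log\rho)\,\eps .
\]
The number $r$ in \eqref{eq:r} does not depend on $\eps$. Hence $\lambda_1$ is lower semicontinuous at $(f,A,\varphi)$.
\end{proof}

\begin{remark}\label{rem:scope}
In Lemma \ref{lem:count} the same field $X$ is started after every past. This is possible because the matrices depend only on the forward itinerary. Over an invertible hyperbolic map, the copies would live on different unstable leaves, and the proof does not apply. We also make no claim that the value of $r$ in \eqref{eq:r} is optimal.
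\end{remark}

\section{Expanding maps and cocycles with uncertain coefficients}\label{sec:appl}

\subsection{The Lyapunov spectrum of an expanding map}

Take $V=TM$ and $A=Df$. The absolutely continuous invariant measure is the equilibrium state of $-\log|\det Df|$, and the measure of maximal entropy is that of the zero potential. Theorem \ref{th:main} gives:

\begin{corollary}
On a closed connected manifold of any dimension, each Lyapunov exponent of the absolutely continuous invariant measure is a continuous function on the space of $C^\infty$ expanding maps. The same holds for the measure of maximal entropy.
\end{corollary}

\subs<br>ection{Uniform convergence for a family of cocycles}

When the coefficients depend on an uncertain parameter, finite time computations approximate the exponents uniformly in that parameter.

\begin{corollary}\label{cor:unif}
Let $z\mapsto(f_z,A_z,\varphi_z)$ be a continuous map from a compact space into the systems of class $C^\infty\times C^\infty\times C^\alpha$. Then, for each $i\le d$,
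\[
\frac1n\int\log\|\Lambda^iA_z^n\|\,d\mu_{f_z,\varphi_z}\longrightarrow(\lambda_1+\dots+\lambda_i)(f_z,A_z,\varphi_z)
\]
as $n\to\infty$, uniformly in $z$.
\end{corollary}

\begin{proof}
Denote the two sides by $\ell_n(z)$ and $\ell(z)$. Both are continuous, the latter by Theorem \ref{th:main}. Subadditivity gives $\ell\le\ell_n\le\ell_k+Ck/n$. Given $\eps>0$, every $z$ has a neighborhood on which $\ell_k<\ell+\eps$ for some $k$. A finite cover proves the claim.
\end{proof}

\begin{example}
A Schr\"odinger operator on a strip of width $w$, with a smooth symmetric $w\times w$ potential $Q$ sampled along the orbits of $f$, has at energy $E$ the transfer matrices
\[
A(x)=\begin{pmatrix}EI-Q(x)&-I\\I&0\end{pmatrix}.
\]
All $2w$ exponents are jointly continuous in $(E,Q,f,\varphi)$, with no restriction on the size of $Q$. Corollary \ref{cor:unif} applies on compact energy intervals.\hfill$\Diamond$
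\end{example}

\section{Conclusion}

We have shown that the Lyapunov spectrum of a smooth cocycle over an expanding map is continuous, in every rank and for every H\"older equilibrium state.

Smoothness keeps transported plane fields regular at most times, and this replaces fiber bunching. A time dependent semi-norm then bounds the time that two fields can spend together near the equator. Counting copies of one field turns this into a bound on its own mean return time, which is uniform in the reducible limit.

The argument gives no modulus of continuity. Its extension to Anosov diffeomorphisms would require a comparison of plane fields on different unstable leaves, see Remark \ref{rem:scope}.

\appendix
\section{Appendix}

\subsection{Proof of Lemma \ref{lem:dich}}\label{pr:dich}

Put $u_t:=u\circ h_t$, which corresponds to the identity cocycle. Call $t$ \emph{visible} if $\max_{R_{\omega_t}}|u_t|\ge\|u_t\|_r/K_*$, with $K_*$ to be chosen. Call $t$ \emph{oscillating} if $\sup_{I_t}|u|>2\inf_{I_t}|u|$. Since the sets $I_t$ decrease, the oscillating times form an initial segment.

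A function $w$ with $\|w\|_r\le1$ that vanishes on $R_a$ has vanishing derivatives of order less than $r$ there, because $R_a$ is the closure of its interior. Hence $|w|\le C\dist(\cdot,R_a)^r$. For fixed $k$, near the limit, $I_k$ lies within $2\theta^k$ of $R_{\omega_0}$. By compactness we can thus choose $K_*=K_*(k)$ such that
\[
\|w\|_r\le1,\quad\max_{R_{\omega_0}}|w|<1/K_*\quad\Longrightarrow\quad\sup_{I_k}|w|\le C\theta^{rk},
\]
with $C$ independent of $k$. Fix $k$ so large that $\rho^{2k}$ absorbs this constant and those in \eqref{eq:LY} and \eqref{eq:flat}. Then $\|u_{t+2k}\|_r\le\rho^{4k}\|u_t\|_r$ for every $t$, with an additional factor $\theta^{rk}$ if $t$ is not visible.

Let $J:=\lfloor n/(2k)\rfloor$. If at most $J/4$ times $t<n$ are visible, then
\[
\sup_{I_n}|u|\le\|u_n\|_r\le C\rho^{2n}\theta^{3rn/8}<\theta^{rn/4}
\]
for large $n$, by \eqref{eq:r}. So on the event in the lemma, more than $J/4$ times are both visible and oscillating.

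At such a time $t$, take a point of $R_{\omega_t}$ where $|u_t|\ge\|u_t\|_r/K_*$. If the next $m$ symbols follow an $f$-itinerary of this point, then $t+m$ is not oscillating. This holds near the limit, for a constant $m$ depending on $K_*$. By the Gibbs property it happens with conditional probability at least some $c>0$. There are at most $m$ times $t$ such that $t$ is oscillating and $t+m$ is not. Hence the expected number of visible oscillating times is at most $m/c$. Markov's inequality completes the proof.\qed

\subsection{Proof of Lemma \ref{lem:reg}}\label{pr:reg}

Fix $n$ so large that the bound in Lemma \ref{lem:dich} is at most $\eps_0/2$, and that $\rho^{2n}$ absorbs the constants in \eqref{eq:LY} and \eqref{eq:flat}. At time $t$, consider $w:=u_t/\|u_t\|_r$ on the set $I_n$ of the sequence $S^t\omega$. Call $t$ \emph{flat} if $\sup_{I_n}|w|<\theta^{rn/4}$. Let $e_t$ be the indicator of the event in Lemma \ref{lem:dich} for $w$.

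If $t$ is not flat and $e_t=0$, then $\inf_{I_n}|w|\ge\frac12\theta^{rn/4}$. In this case
\[
\cN(u_{t+2n})\le2\rho^{6n}\theta^{-rn/4}=:K_0 .
\]

To count the flat times, note that $\|u_{t+2n}\|_r\le\rho^{4n}\|u_t\|_r$ for every $t$. By \eqref{eq:flat}, there is an additional factor $\theta^{rn/4}$ if $t$ is flat. Suppose that $k'$ of the $k$ times $s,s+2n,\dots,s+2n(k-1)$ are flat, where $s<2n$. Comparing with the lower bound $\|u_t\|_r\ge\rho^{-t}\inf|u|$ at $t=s+2nk$, we get
\[
k'\,\frac{rn}4\log\frac1\theta\le6n(k+1)\log\rho+\log\cN(u).
\]
By \eqref{eq:r}, $k'\le\frac{\eps_0}2(k+1)+C\log\cN(u)$. Summing over $s$ gives, for every $T$,
\[
\#\{t<T:\cN(u_t)>K_0\}\le\frac{\eps_0}2T+C\big(1+\log\cN(u)\big)+\sum_{t<T}e_t .
\]
Since $\E[e_t\mid\F_t]\le\eps_0/2$, the choice $T=\tau$ proves \eqref{eq:reg}. Each $e_t$ is $\F_{t+n}$-measurable, so the variables $e_t-\E[e_t\mid\F_t]$ are orthogonal at time distance $n$ or more. Their sum over $t<T$ has variance at most $2nT$, and Chebyshev's inequality gives \eqref{eq:reg2}.\qed

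\subsection{Proof of Lemma \ref{lem:growth}}\label{pr:growth}

We may assume $\eps\le1$. Steps 1--3 concern the limit system only. We identify $V/W$ with $V\cap W^\perp$, and transport its sections by the quotient cocycle $\Pi_{W^\perp}A$. Lemma \ref{lem:reg} applies to this cocycle.

\paragraph{Step 1.}
Let $\mathcal K$ be the set of sections $q$ of $V/W$, on any of the balls, with $|q|\ge1$ and $\|q\|_r\le K_0$. It is compact in $C^0$. We claim that
\begin{equation}\label{eq:step1}
\sup_{q\in\mathcal K}\P\big(\dist(q(x_0),F)\le s\big)\to0\qquad\text{as }s\to0,
\end{equation}
uniformly in the law.

Otherwise, by compactness and \eqref{eq:gibbs}, the event $\Omega:=\{q(x_0)\in F\}$ has positive probability for some $q\in\mathcal K$. Almost everywhere on $\Omega$ we have $\P(\Omega\mid\F_t)\to1$. By Lemma \ref{lem:reg}, almost surely $q_t/\inf|q_t|\in\mathcal K$ for infinitely many $t$. Fix a sequence $\omega$ with both properties. Along a subsequence of these times, $\omega_t$ equals a fixed symbol $b$, and the normalized sections converge uniformly to some $q_*\in\mathcal K$.

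The family $F$ is invariant and contains $W$. So \eqref{eq:gibbs} shows that $q_t$ lies in $F$ outside a subset of $[b]$ whose measure tends to zero. Hence $q_*\in F$ almost everywhere in the interior of $R_b$. There $q_*$ is a slow section, so it takes values in $W$. This contradicts $q_*\perp W$ and $|q_*|\ge1$.

\paragraph{Step 2.}
We claim that for every $p>0$ there is $C$ such that, for all $H\ge1$ and $\|y\|_r\le1$,
\begin{equation}\label{eq:step2}
\P\big(\dist(y(x_0),W)\ge e^{-H},\ \dist(y(x_0),F)<e^{-CH}\big)\le p .
\end{equation}
Put $q:=\Pi_{W^\perp}y$. For a suitable $m\le CH$, the first inequality implies the event $\Omega':=\{\inf_{I_m}|q|\ge e^{-H}/2\}\in\F_m$. On $\Omega'$ we have $\cN(q_m)\le e^{CH}$. So the first time $\sigma\ge m$ with $\cN(q_\sigma)\le K_0$ has conditional mean at most $CH$.

Use Markov's inequality for $\sigma$, and \eqref{eq:step1} at time $\sigma$. Outside a subset of $\Omega'$ of probability $p$, we obtain $\sigma\le CH/p$ and $\dist(q_\sigma(x_\sigma),F)\ge s\inf|q_\sigma|$, where $s>0$ depends only on $p$. Pulling back gives
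\[
\dist(y(x_0),F)\ge\tfrac12s\rho^{-2\sigma}e^{-H},
\]
which proves \eqref{eq:step2}.

\paragraph{Step 3.}
Put $\eta:=\eps\min\{1,\gamma\}/8$. By \eqref{eq:step2}, for $n\ge CH$ and up to a small probability, $\dist(v,W)\ge e^{-H-1}$ implies $\dist(v,F)\ge e^{-\eta n}$.

On the natural extension, the Oseledets theorem gives an invariant splitting $V=V^1\oplus F$, where $V^1$ has the single exponent $\lambda$. Write $v=v'+v''$ accordingly. Outside a set of arbitrarily small measure there is a uniform $c>0$ such that, for all $t\ge0$,
\[
\dist(A^tv,F)\ge c\,e^{(\lambda-\eta)t}\dist(v,F),\qquad\|A^t|_F\|\le c^{-1}e^{(\lambda-\gamma+\eta)t},\qquad|v''|\le c^{-1}.
\]
As $W\subset F$, this gives (a) and (c) for large $n$, each with a factor $2$ to spare. For $t\ge\eps n/2$ it also gives
\[
|A^tv''|\le c^{-3}e^{-2\eta n}|A^tv'|\le|A^tv'| .
\]
Hence $\dist(A^tv,W)\ge\frac12s_t|A^tv|$, where $s_t$ is the sine of the angle between $V^1$ and $F$ at time $t$, and $s_t:=1$ if $F=0$. The sequence $s_t$ is positive and stationary. Choose $\beta$, depending only on $\eps$, such that $\{s_0<4\beta\}$ has measure less than $\eps/4$. Birkhoff's theorem then gives (b), with $2\beta$ in place of $\beta$, up to a probability that tends to zero as $n\to\infty$.

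\paragraph{Step 4.}
We have proved a strengthened statement for the limit system, with $e^{-H-1}$ in the hypothesis and a factor $2$ to spare in each conclusion. Choose $C\ge1$ so large that it fails on a set of $\nu_*$-measure at most $p/(2D)$.

Now fix $n$, and note that $H\le n$. All norms and distances in the lemma are equicontinuous in $\omega$ as $y$ ranges over the unit ball. They converge uniformly as the system tends to the limit. So there is $k$ such that, near the limit, failure of the asserted implication at $\omega$ forces failure of the strengthened statement on the whole cylinder $[\omega_0\dots\omega_k]$. Near the limit we also have $\nu\le2\nu_*$ on the finitely many cylinders of this length. By \eqref{eq:gibbs}, the failure has probability at most $p$.\qed

\end{document}
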